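\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Prob}{Prob}

\title{Uniform exactness of linear groups in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
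A group is uniformly exact if the Cayley graphs of its finitely generated subgroups have property A with constants that depend only on the number of generators. Ozawa proved that free groups are uniformly exact and conjectured the same for linear groups. In this paper we prove the conjecture in characteristic zero: the discrete group $\GL_d(\C)$ is uniformly exact. In particular, every convergent sequence of marked subgroups of $\GL_d(\C)$ converges strongly.

The proof compares the heights of random products along finite subgraphs of Cayley graphs with their Lyapunov exponents, viewed as functions on a space of representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group and $S\subset\Gamma$ a finite symmetric set containing $1$. An \emph{$(\epsilon,R)$-witness} for $S$ is a family of probability measures $(\xi_g)_{g\in\Gamma}$ such that
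\begin{equation}\label{eq:witness}
\xi_g(gS^R)=1,\qquad \|\xi_g-\xi_{gs}\|_1\le\epsilon\qquad(g\in\Gamma,\ s\in S).
\end{equation}
The group is \emph{exact}, or has \emph{property A}, if for all $S$ and $\epsilon>0$ there is a witness for some $R$. Guentner--Higson--Weinberger \cite{GHW} proved that linear groups are exact. Their proof uses absolute values on the field generated by the entries of $S$, and the resulting radius $R$ depends on $S$.

In \cite{Oz}, Ozawa introduced \emph{uniform exactness}: the action of the ultrapower $\Gamma^\U$ on $(\ell_\infty\Gamma)^\U$ is amenable. This holds if $R$ can be chosen to depend only on $\epsilon$ and $|S|$, as one sees by taking ultralimits of the maps $x\mapsto x\xi_{x^{-1}}$. He proved that free groups, limit groups and certain hyperbolic groups are uniformly exact, and he conjectured that all torsion-free hyperbolic groups and all linear groups are.

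The statement about linear groups needs a restriction on the field. The group $\SL_2(\overline{\mathbb F}_p)$ is amenable while its ultrapower is not, so it is not uniformly exact by \cite[Corollary C]{Oz}. In this article we prove the statement over every field of characteristic zero.

\begin{mainthm}\label{thm:main}
For all $d,k$ and $\epsilon>0$ there is $R$ such that every symmetric set $S\subset\GL_d(\C)$ with $1\in S$ and $|S|\le k$ has an $(\epsilon,R)$-witness. In particular, every linear group over a field of characteristic zero is uniformly exact.
\end{mainthm}

The second sentence follows from the first, since finitely generated fields of characteristic zero embed in $\C$. We do not address the part of the conjecture about hyperbolic groups.

The difficulty is already visible for the pair of matrices
\begin{equation}\label{eq:riley}
\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\z&1\end{pmatrix},
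\end{equation}
when $z$ is a root of unity of large order. The generators are uniformly bounded at every place, and the number of archimedean places is unbounded. So there is no fixed finite-dimensional space on which to run the argument of \cite{GHW}. We first describe some consequences of Theorem~\ref{thm:main}, and then the method that replaces this argument.

\subsection{Strong convergence and spectral radii}
Let $F_k$ be the free group of rank $k$ and let $\lambda$ denote the regular representation. A sequence of marked groups $\phi_n\colon F_k\to\Gamma_n$ converges \emph{strongly} to $\phi\colon F_k\to\Gamma$ if $\|\lambda(\phi_n(f))\|\to\|\lambda(\phi(f))\|$ for all $f\in\C[F_k]$. Louder--Magee \cite{LM} showed that each limit group is a strong limit of some sequence of free groups. Ozawa showed that among the subgroups of a uniformly exact group every convergent sequence converges strongly \cite[Corollary C and Proposition D]{Oz}. Thus we obtain:

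\begin{maincor}\label{cor:strong}
Every sequence of marked subgroups of $\GL_d(\C)$ that converges in the space of marked groups converges strongly.
\end{maincor}

For $z\in\GL_d(\C)^k$, let $\rho(z)$ be the spectral radius of the simple random walk generated by $z$. For an irreducible subvariety $X\subset\GL_d(\C)^k$, let $\Gamma_X$ be the quotient of $F_k$ by the relations that hold identically on $X$.

\begin{maincor}\label{cor:radius}
Fix $d$ and $k$.
\begin{enumerate}
\item For every irreducible $X$ and every $\epsilon>0$, one has $|\rho(z)-\rho(\Gamma_X)|<\epsilon$ on a dense Zariski open subset of $X$.
\item The set $\{\rho(z):z\in\GL_d(\C)^k\}$ contains no strictly increasing sequence.
\end{enumerate}
\end{maincor}

For instance, the spectral radius of the pair \eqref{eq:riley} is less than $\sqrt3/2+\epsilon$ for all but finitely many $z\in\C$. By (2), the spectral radii different from $1$ are bounded away from $1$. This uniform non-amenability is due to Breuillard \cite{Br1,Br2}, who derived it from his height gap theorem.

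\subsection{Random products and heights}
If Theorem~\ref{thm:main} fails, there is a sequence of finite subgraphs of Cayley graphs in which all small sets expand. Its generators define a generic sequence of algebraic points $z_n$ on a variety $X$ of representations. The random walk on the finite graphs then defines, in the limit, a random product $\gamma_m$ of $m$ matrices of regular functions on $X$. We call such data a \emph{model}; see Definition~\ref{def:model}.

Because the graphs are finite, the height of $\gamma_m(z_n)$ grows at most like $\sqrt m$. For independent products, linear growth of heights in the Zariski dense semisimple case is closely related to the height gap theorem. Here, however, the steps are constrained by the graph, and loops cannot be multiplied freely. We prove the following substitute.

\begin{mainthm}\label{thm:curve}
For every model with $\dim X\ge1$ there is an irreducible complex algebraic curve in $X$, passing through a point that is generic over $\Qb$, on which the expected pole orders of $\gamma_m$ are $o(m)$.
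\end{mainthm}

From such a curve we construct a counterexample on a variety of smaller dimension. Induction then reduces Theorem~\ref{thm:main} to the theorem of \cite{GHW}.

\subsection{The rank of the Lyapunov functions}
The Lyapunov exponents of $\gamma_m(z)$ define plurisubharmonic functions of $z\in X(\C)$. For independent products in $\SL_2(\C)$ these functions were studied by Deroin--Dujardin \cite{DD}. We consider them for all models at once, and we let $\kappa$ be the generic rank of their complex differentials. There are two cases.
\begin{itemize}
\item[-] If $\kappa=\dim X$, the inequalities of Siu and Zhang force the heights to grow linearly, which is impossible. Deriving a height inequality from non-degeneracy in this way follows Habegger \cite{Ha} and Dimitrov--Gao--Habegger \cite{DGH}. Zhang's theorem is also an ingredient of \cite{Br1}.
\item[-] If $\kappa<\dim X$, the common level sets of the Lyapunov functions are algebraic, and they contain the curves of Theorem~\ref{thm:curve}.
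\end{itemize}
Both cases rest on the fact that the \emph{real} rank of the Lyapunov functions is $2\kappa$. We prove this by rewiring the finite graphs so as to isolate cross-ratios. The step is an analogue, for graphs, of Benoist's non-arithmeticity theorem \cite{Be}.

\subsection{Organization of the paper}
In Section~\ref{sec:prelim} we introduce models and bound their heights. In Section~\ref{sec:lyap} we approximate Lyapunov functions by those of uniformly hyperbolic models, and in Section~\ref{sec:cross} we compute their real rank. Sections~\ref{sec:heights} and \ref{sec:leaves} treat the two cases above and prove Theorem~\ref{thm:curve}. In Section~\ref{sec:descent} we carry out the induction and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:radius}.

\section{Preliminaries}\label{sec:prelim}

We fix a free ultrafilter $\U$ on $\mathbb N$ and an embedding $\Qb\subset\C$. ``For most $n$'' means for a set of $n$ in $\U$, and limits in $n$ are taken along $\U$. Constants never depend on $n$. We write $h$ for the absolute logarithmic Weil height, with $h(a)=h(1:a)$ for a tuple or a matrix $a$.

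\subsection{Models}
Let $W$ be a free product of $\Delta\ge3$ groups of order two, with generators denoted by $\sigma$. A right $W$-set is a $\Delta$-regular graph with a proper edge colouring, where a fixed point of $\sigma$ is a half-edge.

\begin{defn}\label{def:model}
Let $\Sigma\subset\GL_d(\Qb^{\U})$ be finite and symmetric, and write its elements as $s=[s_n]$. A \emph{model} with labels in $\Sigma$ is a sequence of non-empty finite $W$-sets $V_n$ with maps $f_n\colon V_n\to\GL_d(\Qb)$ such that, for most $n$,
\[f_n(x)^{-1}f_n(x\sigma)\in\{s_n:s\in\Sigma\}\quad\text{for all }x,\sigma.\]
The corresponding element of $\Sigma$ is the \emph{label} $\alpha(x,\sigma)$. The model is \emph{trivalent} if $\Delta=3$ and there are no half-edges.
\end{defn}

The maps $f_n$ need not be injective. A graph of bounded degree becomes a $W$-set after we colour its edges and add half-edges with label $1$. In particular, subgraphs of models are models. Any trivalent graph has a properly $3$-coloured bipartite double cover, and we pass to this cover without comment. The label of a path is the product of the labels of its edges.

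Let $\Omega$ be the compact $W$-space of labellings of the Cayley tree of $W$ by $\Sigma$, with opposite orientations having inverse labels. Let $\alpha(\omega,w)$ be the label of the path from $1$ to $w$. Each $x\in V_n$ gives a point of $\Omega$, and the uniform measures on $V_n$ converge to a $W$-invariant probability measure on $\Omega$. This measure is unchanged by passing to covers. We set
\[\gamma_m=\alpha(\omega,w_m),\]
where $\omega$ has this law and $w_m$ is an independent simple random walk on $W$. We use three standard facts.
\begin{enumerate}
\item[(W1)] $\gamma_m^{-1}$ has the law of $\gamma_m$, jointly with any invariant function of $\omega$.
\item[(W2)] If $\gamma_m,\gamma_m'$ come from independent walks and the same $\omega$, then $\gamma_m^{-1}\gamma_m'$ has the law of $\gamma_{2m}$, in the same sense.
\item[(W3)] If $\varphi$ is a real subadditive function on $\langle\Sigma\rangle$, then $\varphi(\gamma_m)/m$ converges almost surely to an invariant function of $\omega$, by Kingman's theorem.
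\end{enumerate}

\begin{lem}\label{lem:extract}
Let $\Omega'\subset\Omega$ be invariant of positive measure, and let $\G_m\subset\Sigma^m\setminus\{1\}$. Suppose that the indicator of $\{\gamma_m\in\G_m\}$ converges in probability to that of $\Omega'$, along a sequence of integers $m$ and along its double. Then for all large $m$ in this sequence there is a trivalent model whose labels lie in $\G_m$, and whose reduced paths of length two have labels in $\G_{2m}$.
\end{lem}

\begin{proof}
Let $a$ be the measure of $\Omega'$. In $V_n$ take $\lceil 8|V_n|/a\rceil$ independent walks of length $m$ with uniform starting points, and view each as an edge joining its endpoints. Keep those whose label and inverse label lie in $\G_m$. For large $m$ and most $n$, at least $4|V_n|$ edges are kept on average. None is a loop, since a closed walk has label $1$ for most $n$.

Two given ends of different walks lie at the same vertex with probability $1/|V_n|$. Given this, they are independent walks from a uniform vertex. Call the pair bad if both edges are kept and one of the two turns between them has label outside $\G_{2m}$. By (W2) the conditional probability of this tends to $0$ with $m$. So for large $m$ there are at most $|V_n|$ bad pairs on average.

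Delete one edge from each bad pair. For some outcome more than $2|V_n|$ edges remain, so there is a subgraph of minimal degree at least $3$. Triple its edges. Replace a vertex with ends $e_1,\dots,e_q$ by $q$ vertices, the $i$-th of which carries copies of $e_i,e_{i+1},e_{i+2}$, with indices modulo $q$.
\end{proof}

\subsection{Expansion}
A graph with a map $f$ on its vertices is \emph{$c$-expanding up to $N$} if every finite set $A$ of vertices with $|f(A)|\le N$ has at least $c|A|$ edges leaving it. A model is \emph{non-amenable} if, for some $c>0$ and some $N_n\to\infty$, the graph $V_n$ is $c$-expanding up to $N_n$.

\begin{prop}\label{prop:reduce}
If Theorem~\ref{thm:main} fails, there is a non-amenable model.
\end{prop}

\begin{proof}
We use Elek's theorem \cite{El}. It states that a graph of bounded degree has property A provided that, for each $c>0$, there is $N$ such that every non-empty finite subgraph contains a set $A$ of at most $N$ vertices with fewer than $c|A|$ edges of the subgraph leaving it. The graph need not be connected, since joining its components to successive vertices of a ray affects neither condition.

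Apply this to the disjoint union of Cayley graphs for which the radii $R$ are unbounded. We get $c>0$ and finite connected subgraphs of Cayley graphs that are $c$-expanding up to $n$. By the Nullstellensatz, the $\Q$-algebra generated by the entries of the generators and of the vertices has a homomorphism to $\Qb$ that keeps the vertices distinct.
\end{proof}

\begin{lem}\label{lem:persist}
Let $Y$ be $c$-expanding up to $N$.
\begin{enumerate}
\item Every cover of $Y$ is $c$-expanding up to $N$.
\item Let $Y'\subset Y$ be a non-empty finite subgraph, and suppose that at most $c|Y'|/4$ edge ends at its vertices belong to edges of $Y$ missing from $Y'$. Then $Y'$ has a non-empty connected subgraph that is $(c/4)$-expanding up to $N$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $a(x)$ count the points of $A$ above $x$. At least $\sum_{x\sim y}|a(x)-a(y)|$ edges leave $A$. Now apply the hypothesis to the level sets of $a$.

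If (2) fails, we can exhaust $Y'$ by successively removing sets $A_i$ with $|f(A_i)|\le N$ and with fewer than $c|A_i|/4$ edges to what remains. The boundaries of the $A_i$ in $Y$ then have total size less than $3c|Y'|/4$, a contradiction.
\end{proof}

\subsection{The parameter space}
Fix a model. Let $K\subset\Qb^\U$ be the field generated over $\Qb$ by the entries of $\Sigma$, and let $t$ be its transcendence degree. Choose a smooth irreducible closed subvariety $X\subset\mathbb A^M$ with function field $K$, on which these entries are regular. Thus
\[\Gamma=\langle\Sigma\rangle\subset\GL_d(\mathcal O(X)),\qquad \dim X=t.\]
The inclusion $\mathcal O(X)\subset\Qb^\U$ is given by points $z_n\in X(\Qb)$, and $s_n=s(z_n)$ for most $n$. The sequence $(z_n)$ is \emph{generic}: it avoids any given proper subvariety for most $n$. We fix a number field $k_0\ni\sqrt{-1}$ over which $X$ and $\Sigma$ are defined.

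Until Section~\ref{sec:descent} we keep $X$, $\Gamma$ and $(z_n)$ fixed, and we consider \emph{all} models with labels in finite subsets of $\Gamma$.

\subsection{Heights grow slowly}

\begin{lem}\label{lem:slow}
For each model there is $C$ such that, for every $m\geq1$ and most $n$,
\[\E\,h(\gamma_m(z_n))\le C\sqrt m\,(1+h(z_n)).\]
\end{lem}

\begin{proof}
Let $x_0,x_1,\dots$ be the stationary walk on $V_n$, and fix a place $v$. Let $D_v\ge0$ be the logarithm of the largest operator norm at $v$ of a matrix $s_n$. By the Iwasawa decomposition, $f_n(x)$ is an upper triangular matrix $b(x)$ times an isometry.

Each function $\beta=\log|b_{ii}|_v$ is $D_v$-Lipschitz on $V_n$. By reversibility, $\beta(x_j)-\beta(x_0)$ is half the difference of a forward and a backward martingale sum, with increments at most $2D_v$. This is the Lyons--Zheng decomposition; see \cite{NPSS}. Doob's inequality gives
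\[\E\max_{j\le m}|\beta(x_j)-\beta(x_0)|\le CD_v\sqrt m.\]

Expand an entry of the product of the triangular matrices $b(x_{j-1})^{-1}b(x_j)$. It is a sum of at most $(m+1)^d$ terms. Each term has fewer than $d$ off-diagonal factors and at most $d$ telescoping runs of diagonal factors. Hence
\[\E\log^+\|f_n(x_0)^{-1}f_n(x_m)\|_v\le C\sqrt m\,(D_v+1_{v\mid\infty}),\]
with $C$ depending only on $d$.

The normalized sum of the $D_v$ is at most $C(1+h(z_n))$, so summing over $v$ gives the bound for the walk on $V_n$. Finally, for most $n$ each value of $\gamma_m$ is at least half as likely on $V_n$ as in the limit.
\end{proof}

\section{Lyapunov functions}\label{sec:lyap}

The \emph{Lyapunov functions} of a model are the functions on $X(\C)$ given by
\begin{equation}\label{eq:lyap}
L^j(z)=\lim_{m\to\infty}\frac1m\,\E\log\|\Lambda^j\gamma_m(z)\|,\qquad 1\le j<d.
\end{equation}
We use the Hilbert--Schmidt norm. Along powers of two, the terms of \eqref{eq:lyap} form a decreasing sequence of smooth plurisubharmonic functions. They are non-negative by (W1), and they are at most $C\log(2+|z|)$. So $L^j$ is plurisubharmonic and locally bounded.

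In this section we show that, to first order and almost everywhere, all these functions are controlled by uniformly hyperbolic models.

\subsection{Schottky models}
Fix $j$, a linear form $\ell$ on $\Lambda^j\C^d$ and a vector $v$ with $\ell(v)\ne0$. For a path $p$ or a group element, let $A_p$ be the $j$-th exterior power of its label and put $P_p=\ell(A_pv)$.

\begin{defn}
A trivalent model is \emph{Schottky} on an open set $U\subset X(\C)$, in degree $j$, if there are $\ell,v$ defined over $k_0$ and constants $C$ and $\theta<1$ such that on $U$, for most $n$ and all reduced paths,
\begin{gather}
\|A_p\|\le C|P_p|,\qquad C^{-1}\le\left|\frac{P_{pq}}{P_pP_q}\right|\le C,\label{eq:S1}\\
\left|\frac{P_{pwq}P_w}{P_{pw}P_{wq}}-1\right|\le C\theta^{|w|}.\label{eq:S2}
\end{gather}
We let $\T(U)$ be the real span of the functions $L^j$ of all such models, in all degrees.
\end{defn}

The simple random walk on a trivalent tree has speed $1/3$, and its position is uniform given its distance from the root. So \eqref{eq:S1} gives
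\begin{equation}\label{eq:nb}
3L^j=\frac1r\,\E\log|P_p|+O(1/r)\quad\text{on }U,
\end{equation}
where $p$ is a uniform reduced path of length $r$. In particular, the functions in $\T(U)$ are pluriharmonic on $U$.

The following criterion is a form of the avalanche principle of Goldstein--Schlag \cite{GS}. For an oriented edge $e$ with $P_e\neq0$ put
\[v_e=A_ev/P_e,\qquad \ell_e=\ell A_e/P_e,\qquad E_e=A_e/P_e-v_e\ell_e.\]
Then $\ell E_e=0$ and $\|E_e\|\le C\|\Lambda^2A_e\|/|P_e|^2$.

\begin{lem}\label{lem:avalanche}
Let $B\ge1$ and $\eta\le1/2$. Suppose that on $U$, for all reduced paths $ee'$ of a trivalent model,
\[\|v_e\|,\|\ell_e\|\le B,\qquad \|E_e\|\le\frac{\eta}{10B^4},\qquad |P_{ee'}|\ge\frac{|P_eP_{e'}|}{B}>0.\]
Then \eqref{eq:S1} and \eqref{eq:S2} hold. Moreover, for a reduced path of length $r\ge2$,
\begin{equation}\label{eq:avalanche}
P_{e_1\cdots e_r}=e^{\varphi}\prod_{i<r}P_{e_ie_{i+1}}\Big/\prod_{1<i<r}P_{e_i},
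\end{equation}
with $\varphi$ holomorphic on $U$ and $|\varphi|\le r\eta$.
\end{lem}

\begin{proof}
Let $D_e$ be the set of $x$ with $\ell(x)=1$ and $\|x-v_e\|\le 2\eta/(5B^2)$. We have $\ell_e(v_{e'})=P_{ee'}/(P_eP_{e'})$. So for $x\in D_{e'}$ the ratio $\ell_e(x)/\ell_e(v_{e'})$ is within $2\eta/5$ of $1$, and
\[A_ex=P_e\,\ell_e(x)\,T_e(x),\qquad T_e(x)=v_e+\frac{E_ex}{\ell_e(x)}.\]
Using $\|x\|\le2B$ and $|\ell_e(x)|\ge1/(2B)$, we see that $T_e$ maps $D_{e'}$ into $D_e$ and is $\eta$-Lipschitz.

Put $x_r=v_{e_r}$ and $x_i=T_{e_i}(x_{i+1})$. Then
\[P_{e_1\cdots e_r}=\prod_{i\le r}P_{e_i}\prod_{i<r}\ell_{e_i}(x_{i+1}).\]
This gives \eqref{eq:avalanche}. Changing the path beyond its $(i+k)$-th edge moves $x_i$ by $O(\eta^k)$. This gives \eqref{eq:S2} and the second part of \eqref{eq:S1}.

Finally, for a unit vector $y$, the vector $A_{e_r}y/P_{e_r}=\ell_{e_r}(y)v_{e_r}+E_{e_r}y$ is a bounded linear combination of two points of $D_{e_r}$. Replacing $x_r$ by such a point changes the product above by a bounded factor. Hence $\|A_p\|\le C|P_p|$.
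\end{proof}

\subsection{Differentials}
For $z\in X(\C)$ let $N_z$ be the complex span of the covectors $\partial u(z)$, where $u\in\T(U)$ for some neighbourhood $U$ of $z$. We define
\[\kappa=\max_z\dim N_z.\]

\begin{prop}\label{prop:gradient}
If $L$ is a Lyapunov function of any model, then $\partial L(z)\in N_z$ for almost every $z$.
\end{prop}

\begin{proof}
We use two facts on plurisubharmonic functions $\varphi_m\to\varphi$ converging in $L^1_{\rm loc}$ \cite[Section 3.2]{Ho}. Their gradients converge in $L^1_{\rm loc}$, and $\limsup\varphi_m(z_m)\le\varphi(z)$ whenever $z_m\to z$.

By (W3) and Fubini's theorem, $m^{-1}\log\|\Lambda^j\gamma_m\|$ converges almost surely, almost everywhere and in $L^1_{\rm loc}$, to a plurisubharmonic function $L^j_\omega$. It depends invariantly on $\omega$, and $\partial L^j=\E\,\partial L^j_\omega$. We have $L^0_\omega=0$, and $L^d_\omega=0$ by (W1). The \emph{gap}
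\[g^j_\omega=2L^j_\omega-L^{j-1}_\omega-L^{j+1}_\omega\]
is non-negative, and its gradient vanishes almost everywhere on its zero set. So each $\partial L^i_\omega(z)$ is a linear combination of the $\partial L^j_\omega(z)$ with $g^j_\omega(z)>0$. It suffices to show that these lie in $N_z$.

Fix $j$. The average of $|\log|\ell(Av)|-\log\|A\||$ over unit vectors $\ell,v$ is bounded independently of $A$. So for almost every $\ell,v$, the functions $m^{-1}\log|P_{\gamma_m}|$ also converge almost surely to $L^j_\omega$ in $L^1_{\rm loc}$ along powers of two. Fix such $\ell,v$. Along a subsequence and its double, and for almost every $z$, the values and gradients of these functions at $z$ converge in probability to those of $L^j_\omega$.

Fix such a $z$. Let $(\lambda,g,\zeta)$, with $g>0$, be in the essential range of $(L^j_\omega(z),g^j_\omega(z),\partial L^j_\omega(z))$. Concavity in $j$ gives $\lambda\ge g/2$. For $\epsilon<g/100$, let $\G_m$ consist of the $\gamma\in\Sigma^m$ that satisfy
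\[\|A_\gamma\|<e^{(\lambda+\epsilon)m},\qquad\|\Lambda^2A_\gamma\|<e^{(2\lambda-g+\epsilon)m}\]
on the ball of radius $e^{-\epsilon m}$ about $z$, and
\[|P_\gamma(z)|>e^{(\lambda-\epsilon)m},\qquad \big|m^{-1}\partial\log|P_\gamma|(z)-\zeta\big|<\epsilon.\]
The norm $\|\Lambda^2A_\gamma\|$ is comparable to $\|\Lambda^{j-1}\gamma\|\,\|\Lambda^{j+1}\gamma\|$. So for all but countably many $\epsilon$, Lemma~\ref{lem:extract} applies to the sets $\G_m$ with $m$ large, and gives a trivalent model.

Let $U$ be the ball of radius $e^{-8\epsilon m}$ about $z$. By Cauchy's estimates, $|P_e|$ and $|P_{ee'}|$ are at least half their values at $z$ on $U$. Hence Lemma~\ref{lem:avalanche} applies on $U$, with $B=e^{6\epsilon m}$ and $\eta=e^{-gm/2}$. Its hypotheses hold with room to spare, so they persist for nearby $\ell,v$ defined over $k_0$. Thus the model is Schottky on $U$.

Let $u$ be its Lyapunov function in degree $j$. By \eqref{eq:nb}, \eqref{eq:avalanche} and Cauchy's estimate for $\varphi$,
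\[3\,\partial u(z)=2m\zeta-m\zeta+O(\epsilon m)+O(\eta e^{8\epsilon m}).\]
Letting $m\to\infty$ and then $\epsilon\to0$ shows that $\zeta\in N_z$.
\end{proof}

\section{Cross-ratios}\label{sec:cross}

In this section we prove that the Lyapunov functions have real rank $2\kappa$.

\subsection{Rewiring}
Fix a Schottky model on $U$ and a labelled tree $\omega$ in the support of its limit law, with root $o$. For vertices $x,y$ put $Q(x,y)=P_{[x,y]}P_{[y,x]}$. By \eqref{eq:S1} and \eqref{eq:S2}, for distinct ends $a,b$ the limit
\[\K(a,b)=\lim_{x\to a,\ y\to b}\frac{Q(x,y)}{Q(x,o)Q(o,y)}\]
exists uniformly on $U$. It is holomorphic, non-vanishing and continuous in $(a,b)$. It has two further properties.
\begin{enumerate}
\item[(K1)] If the rays from $o$ to $a$ and $b$ separate at $x$, then $|\K(a,b)Q(o,x)^2|$ is bounded above and below.
\item[(K2)] All minors $\det(\K(a_i,b_j))$ of size greater than $\binom dj^2$ vanish.
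\end{enumerate}
Property (K2) holds because $Q(x,y)$ is the pairing of a covector depending on $x$ with a vector depending on $y$, in a space of that dimension.

\begin{lem}\label{lem:rewire}
Let $\phi$ be a finite real linear combination of evaluations at points of $U$, and suppose that $\phi$ vanishes on $\T(U)$. Then almost surely, for all distinct ends $a,b,a',b'$,
\[\phi\left(\log\left|\frac{\K(a,b)\K(a',b')}{\K(a,b')\K(a',b)}\right|\right)=0.\]
\end{lem}

\begin{proof}
Suppose not. Exchanging $b$ and $b'$ changes the sign. So by \eqref{eq:S2} there are $r$ and $s>0$ with the following property. For most $n$, a proportion at least $s$ of the vertices of $V_n$, taken as roots in the universal cover, have four distinct vertices $a,b,a',b'$ at distance $r$ such that
\begin{equation}\label{eq:signal}
\phi\left(\log\left|\frac{Q(x,y)Q(x',y')}{Q(x,y')Q(x',y)}\right|\right)\ge s
\end{equation}
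for all vertices $x,y,x',y'$ beyond $a,b,a',b'$ respectively.

Let $k$ be large and put $N=2k+2r$. At each vertex of $V_n$, group the reduced paths of length $N$ into triples that start with three different colours. Make each triple a vertex, and glue each path to its reverse. This gives a trivalent graph whose edges are the reduced paths of length $N$. Let $Y_1$ consist of two copies of it.

For each root as above, consider the paths $[x,y]$ of length $N$ with $x$ at depth $k$ beyond $a$ and $y$ beyond $b$. There are at least $2^{2k}$ of them, and $y$ has depth at least $k$. Match $2^{2k}$ of these, taken in the first copy, with as many analogous paths $[x',y']$, taken in the second copy. An edge of $Y_1$ occurs in at most $C(r)$ of these pairs. So we can select disjoint pairs covering a proportion $c>0$ of the edges, with $c$ independent of $k$.

Let $Y_2$ be obtained by replacing each selected pair by $[x,y']$ and $[x',y]$, leaving the four ends attached to the same vertices of $Y_1$. Reduced paths of $Y_1$ and $Y_2$ give reduced paths of $V_n$. Hence both are Schottky models on $U$, and $\phi$ vanishes on their Lyapunov functions $u_1,u_2$.

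By \eqref{eq:S2}, the quantity $\log|P_{pq}/(P_pP_q)|$ is determined, up to $O(\theta^k)$, by the last $k$ labels of $p$ and the first $k$ labels of $q$. Telescoping in \eqref{eq:nb}, we find that $3u_i$ is the sum of three terms:
\begin{itemize}
\item[-] the limit of the average of $\log|P_e|$ over the oriented edges of $Y_i$;
\item[-] the limit of an average over turns, depending only on the first $k$ labels at each edge end;
\item[-] an error $O(\theta^k)$.
\end{itemize}
The second term is the same for $Y_1$ and $Y_2$. By \eqref{eq:signal}, the values of $\phi$ on the first terms differ by at least $cs/4$. Thus $cs=O(\theta^k)$, which fails for large $k$.
\end{proof}

\subsection{The real rank}

\begin{lem}\label{lem:disc}
Let $D\to U$ be a holomorphic map from a disc. If the pull-back of $\T(U)$ to $D$ is finite-dimensional, then it consists of constants.
\end{lem}

\begin{proof}
Let $E$ be the span of this pull-back and the constants. Let $\widetilde E$ be the finite-dimensional real space of holomorphic functions on $D$ with real part in $E$. Fix a Schottky model on $U$. Among continuous functions, $E$ is cut out by countably many combinations of evaluations. So by Lemma~\ref{lem:rewire}, almost surely all cross-ratios of $\K$ lie in $\exp\widetilde E$ on $D$. Fix such a tree.

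By (K2) we can choose distinct ends $a_1,\dots,a_q,b_1,\dots,b_q$ with $\det(\K(a_i,b_j))\not\equiv0$ on $D$ and with $q$ maximal. Normalize the kernel by
\[\K'(a,b)=\frac{\K(a,b)\K(a_1,b_1)}{\K(a,b_1)\K(a_1,b)}.\]
Let $D'\subset D$ be a closed disc on which the determinant does not vanish. Let $Z$ be a cylinder of ends that contains none of the $a_i,b_j$.

For distinct $a,b\in Z$, the minor of size $q+1$ vanishes. This expresses $\K'(a,b)$ on $D'$ as a bilinear form, with fixed holomorphic coefficients, in the functions $\K'(a,b_j)$ and $\K'(a_i,b)$. These functions are exponentials of elements of a bounded subset of $\widetilde E$. Hence the $\K'(a,b)$ belong to a real-analytic family of functions on $D'$ with parameters in a compact box.

By o-minimality of the real field with restricted analytic functions \cite{vdD}, the zero set of $\operatorname{Re}\K'(a,b)$ on any segment in $D'$ has a uniformly bounded number of components. So the argument of the non-vanishing function $\K'(a,b)$ has uniformly bounded oscillation on $D'$. Therefore $\log|\K'(a,b)|$ has uniformly bounded oscillation on a smaller disc $D''$. By (K1), the same holds for $\log|Q(o,x)|$, for all vertices $x$ in the subtree defining $Z$.

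Almost every ray $(x_r)$ enters such a subtree. The harmonic functions $r^{-1}\log|Q(o,x_r)|$ are locally uniformly bounded on $D$, and all their limits are constant on $D''$, hence on $D$. Taking expectations and using \eqref{eq:nb}, we see that the Lyapunov function of the model is constant on $D$.
\end{proof}

\begin{prop}\label{prop:rank}
There are a ball $U\subset X(\C)$ and functions $u_1,\dots,u_{2\kappa}\in\T(U)$ whose real differentials are independent at every point of $U$.
\end{prop}

\begin{proof}
Choose $U_0$ such that $\T=\T(U_0)$ has complex rank $\kappa$ at some point. Choose a ball $U\subset U_0$ on which the complex rank is $\kappa$ and the real rank is a constant $q$. After shrinking $U$, every $u\in\T$ is a smooth function of fixed $u_1,\dots,u_q\in\T$ with independent differentials.

Suppose that $q<2\kappa$, and let $J$ be the complex structure. Then there is a tangent vector $\xi$ with $du(\xi)=0$ for all $u\in\T$, but with $du(J\xi)\ne0$ for some $u\in\T$. Take a real-analytic arc tangent to $\xi$ in a level set of $(u_1,\dots,u_q)$, and complexify it to a disc $D$.

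For each $u\in\T$ there are constants $c_i$ with $du=\sum c_i\,du_i$ at all points of the arc. The harmonic function $u-\sum c_iu_i$ on $D$ has zero gradient along the arc, so it is constant. Hence the pull-back of $\T$ to $D$ is finite-dimensional. By Lemma~\ref{lem:disc} it consists of constants, which contradicts $du(J\xi)\ne0$.
\end{proof}

\section{The rank is not maximal}\label{sec:heights}

We use two classical inequalities.
\begin{itemize}
\item[-] \emph{Siu's inequality} \cite[Theorem 2.2.15]{La}. If $A$ and $H$ are nef $\Q$-divisors on a projective variety of dimension $t$, and $A^t>t\,A^{t-1}\cdot H$, then $A-H$ is big. In that case $h_A\ge h_H-O(1)$ outside a proper closed subset.
\item[-] \emph{Zhang's inequality} \cite{Zh,DP}. Let $Y\subset\mathbb G_m^{t+1}$ be an irreducible hypersurface with equation $F$. Let $\hat h(F)$ be the normalized sum, over all places, of the logarithmic Mahler measures of $F$, with the Gauss norm at finite places. For every $a<\hat h(F)/((t+1)\deg F)$, the points of $Y$ of height at most $a$ are not Zariski dense.
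\end{itemize}

\begin{prop}\label{prop:notmax}
If $t\ge1$, then $\kappa<t$.
\end{prop}

\begin{proof}
Suppose that $\kappa=t$, and take $U$ from Proposition~\ref{prop:rank}. Choose $z_*\in U$ and $u_0\in\T(U)$ with $u_0(z_*)>0$. The differentials at $z_*$ of the functions in $\T(U)$ that vanish at $z_*$ span a real subspace of codimension at most one. So we can choose $u_1,\dots,u_t\in\T(U)$ that vanish at $z_*$ and whose complex differentials are independent there. Shrink $U$ so that $u_0$ is bounded below by a positive constant. The constants $c,C$ below do not depend on $\epsilon$ or $N$.

\medskip
\emph{Auxiliary functions.} For every $\epsilon>0$ there are arbitrarily large $N$ and non-zero $R_0,\dots,R_t\in k_0(X)$, given by quotients of polynomials of degree at most $CN$, such that
\begin{align}
\big|N^{-1}\log|R_i|-u_i\big|&\le\epsilon\quad\text{on }U,\label{eq:Rarch}\\
h(R_i(z_n))&\le\epsilon N(1+h(z_n))\quad\text{for most }n.\label{eq:Rheight}
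\end{align}
Indeed, each $u_i$ is a linear combination of Lyapunov functions of Schottky models. Each of these is uniformly approximated by $m^{-1}\E\log|P_{\gamma_m}|$. Approximate the coefficients of the resulting finite sum by fractions with denominator $N$, and let $R_i$ be the corresponding product of powers of the $P_\gamma$. Lemma~\ref{lem:slow} gives \eqref{eq:Rheight} once $m$ is large.

For small $\epsilon$, the map $(N^{-1}\log R_i)_{1\le i\le t}$ is close near $z_*$, up to a purely imaginary translation, to a fixed local biholomorphism that sends $z_*$ to $0$. Therefore, for every $\zeta$ in the unit torus $(S^1)^t$:
\begin{equation}\label{eq:solutions}
\begin{gathered}
\text{the system $R_i=\zeta_i$ $(1\le i\le t)$ has at least $cN^t$ simple solutions in $U$,}\\
\text{and $|R_0|\ge e^{cN}$ at each of them.}
\end{gathered}
\end{equation}

\medskip
\emph{Unbounded heights.} Suppose that $h(z_n)\to\infty$. Resolve the rational map $(1:R_1:\dots:R_t)$ on the projective closure of $X$. Let $A$ and $H$ be the pull-backs of the hyperplane classes of $\mathbb P^t$ and $\mathbb P^M$. Then $A^t\ge cN^t$ by \eqref{eq:solutions}, and $A^{t-1}\cdot H\le CN^{t-1}$ by B\'ezout's theorem. Siu's inequality and the genericity of $(z_n)$ give
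\[\sum_{i=1}^t h(R_i(z_n))\ge c'Nh(z_n)-O(1)\]
for most $n$, with $c'>0$ independent of $\epsilon$. This contradicts \eqref{eq:Rheight} for small $\epsilon$.

\medskip
\emph{Bounded heights.} Suppose now that $h(z_n)$ is bounded for most $n$. Let $Y$ be the closure of the image of $(R_0,\dots,R_t)$. It is a hypersurface, with an equation $F$ over $k_0$. Let $\delta$ be the degree of $X$ over $Y$. Then $\delta\deg F\le CN^t$.

Let $F_0$ be the leading coefficient of $F$ in the first variable. At every place, the Mahler measure of $F$ is at least that of $F_0$. At our complex place, Jensen's formula says that the difference of their logarithms is the average over $\zeta\in(S^1)^t$ of $\sum\log^+|y|$, where $y$ runs over the roots of $F(\cdot,\zeta)$. By \eqref{eq:solutions} this is at least $c^2N^{t+1}/\delta$. Since $\hat h(F_0)\ge0$, we obtain
\[\frac{\hat h(F)}{\deg F}\ge\frac{c^2N^{t+1}}{[k_0:\Q]\,\delta\deg F}\ge c'N.\]
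The images of the points $z_n$ are generic in $Y$. So Zhang's inequality contradicts \eqref{eq:Rheight} for small $\epsilon$.
\end{proof}

\section{Algebraic level sets}\label{sec:leaves}

\subsection{Products of differentials}
Lyapunov functions need not be smooth, so we begin with a convergence statement. Let $\beta$ be the Fubini--Study form on $X(\C)\subset\C^M$.

\begin{lem}\label{lem:minors}
Let $v_1,\dots,v_p$ be decreasing limits of smooth non-negative plurisubharmonic functions $v_i^k$. Then $dv_1^k\wedge\dots\wedge dv_p^k$ converges in $L^1_{\rm loc}$ to the pointwise product $dv_1\wedge\dots\wedge dv_p$.
\end{lem}

\begin{proof}
It suffices to show that every product $\partial v_1^k\wedge\dots\wedge\partial v_p^k$ with $p\le t$ is Cauchy in $L^2_{\rm loc}$. The limit is then identified by the convergence of the gradients.

We change one factor at a time. Put $w=v_1^k-v_1^l$. For smooth plurisubharmonic $v\ge0$ we have $2\,dv\wedge d^cv\le dd^c(v^2)$. So the squared norm of the difference is at most $C\,dw\wedge d^cw\wedge T$, where $T$ is the product of $\beta^{t-p}$ and of forms $dd^c(v^2)$ for the other factors. For a cut-off function $\chi$, integration by parts gives
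\[\int\chi\,dw\wedge d^cw\wedge T\le C\int_{\operatorname{supp}\chi}|w|\,(\beta+dd^cv_1^k+dd^cv_1^l)\wedge T.\]
The measures on the right are dominated by Monge--Amp\`ere measures of uniformly bounded plurisubharmonic functions. Decreasing sequences of bounded plurisubharmonic functions converge in capacity \cite{BT}. So the right side tends to $0$.
\end{proof}

\subsection{The leaves}
We use Alexander's theorem \cite{Al}: a closed locally rectifiable current of bidimension $(p,p)$ is a locally finite integer combination of analytic sets.

\begin{prop}\label{prop:leaves}
Let $\mathcal F$ be a countable family of Lyapunov functions. There is an irreducible complex algebraic subvariety $Z\subset X$ of dimension $t-\kappa$ such that all $L\in\mathcal F$ are constant on its smooth locus, and this locus contains a point that is generic over $\Qb$.
\end{prop}

\begin{proof}
If $\kappa=0$, Proposition~\ref{prop:gradient} allows us to take $Z=X$. Otherwise take $U$ and $u=(u_1,\dots,u_{2\kappa})$ from Proposition~\ref{prop:rank}. These functions are defined on all of $X(\C)$. Put
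\[\Theta=du_1\wedge\dots\wedge du_{2\kappa}.\]
By Proposition~\ref{prop:gradient}, at almost every point the complex differentials of the $u_i$ and of all $L\in\mathcal F$ lie in a space of dimension at most $\kappa$. Therefore, almost everywhere, $\Theta$ has type $(\kappa,\kappa)$ and $dL\wedge\Theta=0$. Moreover $\ker du$ is a complex subspace where $\Theta\neq0$.

Let $\chi$ and $\psi$ be smooth functions on $\R^{2\kappa}$ and $\R$. Apply Lemma~\ref{lem:minors} to the approximants in \eqref{eq:lyap}. We get, in the sense of currents,
\begin{equation}\label{eq:closed}
d\big(\chi(u)\psi(L)\Theta\big)=\chi(u)\psi'(L)\,dL\wedge\Theta=0.
\end{equation}

We next claim that for each $B>0$,
\begin{equation}\label{eq:mass}
\int_{|u|<B}|\Theta|\,\beta^t<\infty.
\end{equation}
Write $u_i=a_i-b_i$, where $a_i,b_i$ are non-negative combinations of Lyapunov functions. Let $a_i^k,b_i^k,u_i^k$ be their smooth approximants, and put $\Psi_k=\sum_i\log(e^{a_i^k}+e^{b_i^k})$. These functions are plurisubharmonic, and they are at most $C\log(2+|z|)$ with $C$ independent of $k$. So the integrals $\int(dd^c\Psi_k)^\kappa\wedge\beta^{t-\kappa}$ are bounded, by the comparison theorem for functions of logarithmic growth \cite{De}. On $\{|u^k|<B\}$ we have $dd^c\Psi_k\ge c\sum du_i^k\wedge d^cu_i^k$. Also, since $\Theta$ has type $(\kappa,\kappa)$,
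\[|\Theta|\,\beta^t\le C\Big(\sum du_i\wedge d^cu_i\Big)^\kappa\wedge\beta^{t-\kappa}.\]
Fatou's lemma now gives \eqref{eq:mass}.

Up to a null set, $\{\Theta\ne0\}$ is a countable union $X'$ of compact sets on which $u$ agrees, to first order, with $C^1$ maps. Let $S_w$ be the current of integration on $X'\cap u^{-1}(w)$, co-oriented by $\Theta$. By the coarea formula,
\[\chi(u)\psi(L)\Theta=\int\chi(w)\,\psi(L)S_w\,dw.\]
For almost every $w$, the current $S_w$ is rectifiable and has complex tangent planes, and by \eqref{eq:mass} it has finite Fubini--Study mass. By \eqref{eq:closed}, applied to countably many test functions, we may also assume that $\psi(L)S_w$ is closed for all $L\in\mathcal F$ and all $\psi$.

Taking $\psi=1$, Alexander's theorem shows that $S_w$ is a holomorphic chain. Its components have finite volume, so they are algebraic by the theorems of Bishop \cite{Bi} and Chow. Since $\psi(L)S_w$ is closed, each $L$ is almost everywhere constant on each component. Being plurisubharmonic, it is constant on the smooth locus of that component.

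On $U$, for almost every $w$, the current $S_w$ is integration on the smooth level set of $u$. Almost every point of $U$ is generic over $\Qb$. So we can choose $w$, and a component $Z$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:curve}}
For each pair of finite subsets $G,G'\subset\Gamma$, choose, if there is one, a trivalent model with labels in $G$ whose reduced paths of length two have labels in $G'$. Let $\mathcal F$ be the countable family of their Lyapunov functions.

By Propositions~\ref{prop:notmax} and \ref{prop:leaves}, there is an irreducible algebraic curve $\mathcal C\subset X$ through a generic point such that all $L\in\mathcal F$ are constant on $\mathcal C$ outside a finite set. Let $\tau$ be a local parameter at a point at infinity of its normalization.

Apply (W3) to the pole order of $\Lambda^j\gamma_m$ at $\tau=0$, and call the limit $\lambda^j_\omega$. This is concave in $j$ and vanishes for $j=0$ and $j=d$. We must show that $\lambda^1_\omega=0$ almost surely. If not, then for some $j$ there is a pair $(\lambda,g)$, with $g>0$, in the essential range of
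\[(\lambda^j_\omega,\ 2\lambda^j_\omega-\lambda^{j-1}_\omega-\lambda^{j+1}_\omega).\]
As before, $\lambda\ge g/2$.

Choose $\ell,v$ so general that $P_\gamma$ and $A_\gamma$ have the same pole order for all $\gamma\in\Gamma$. Let $\G_m$ consist of the $\gamma\in\Sigma^m$ for which this order is within $\epsilon m$ of $\lambda m$, and for which the pole order of $\Lambda^2A_\gamma$ is less than $(2\lambda-g+\epsilon)m$. For a suitable $\epsilon<g/100$ and large $m$, Lemma~\ref{lem:extract} shows that a model was chosen for the pair $(\G_m,\G_{2m})$.

For small $\tau$, Lemma~\ref{lem:avalanche} applies to this model, with $B=|\tau|^{-6\epsilon m}$ and $\eta=|\tau|^{gm/2}$. By \eqref{eq:avalanche}, its Lyapunov function in degree $j$ satisfies
\[3L^j\ge(\lambda-3\epsilon)\,m\log(1/|\tau|)-O(1).\]
This is unbounded as $\tau\to0$, although $L^j\in\mathcal F$. The contradiction proves the theorem.\qed

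\section{Descent}\label{sec:descent}

\subsection{Almost invariant lattices}
Fix a model with $t\ge1$, and let $\mathcal C$ be the normalization of the curve given by Theorem~\ref{thm:curve}. Restriction to $\mathcal C$ is injective on $K$. Choose a finite map $y\colon\mathcal C\to\mathbb A^1$. Then $\mathcal O(\mathcal C)$ is a free $\C[y]$-module, and restriction of scalars gives an embedding
\[\Gamma\subset\GL_D(\mathcal A[y]),\]
where $\mathcal A\subset\C$ is a finitely generated ring. In these terms, Theorem~\ref{thm:curve} says that $\E\deg\gamma_m=o(m)$.

Put $\mathcal M=\mathcal A[y,y^{-1}]^D$ and $\mathcal M_0=\mathcal A[y^{-1}]^D$. Let $\mathcal X$ be the set of $\mathcal A$-submodules $I\subset\mathcal M$ such that $\mathcal M/I$ is torsion-free over $\mathcal A$ and, for some $R$,
\[y^{-R}\mathcal M_0\subset I\subset y^R\mathcal M_0.\]
For fixed $R$, such modules correspond to subspaces of a finite-dimensional vector space over the fraction field of $\mathcal A$. So $\mathcal X$ is a countable $\Gamma$-set. The elements of any stabilizer have bounded degree.

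\begin{prop}\label{prop:reiter}
For every $\epsilon>0$ there is a measurable map $\xi\colon\Omega\to\Prob(\mathcal X)$ with
\[\E\,\|\xi_\omega-\alpha(\omega,\sigma)\xi_{\omega\sigma}\|_1\le\epsilon\quad\text{for all }\sigma.\]
\end{prop}

\begin{proof}
Let $b$ bound the degrees of the labels.

\medskip
\emph{Averaging over sectors.} Let $\mathbb F$ be any field, and put $O=\mathbb F[[y^{-1}]]$. Consider an $O$-lattice $J$ and a complete flag $\mathfrak f$ in $\mathbb F((y^{-1}))^D$. For integers $a_1\ge\dots\ge a_D$ put
\[J(\mathfrak f,a)=\sum_i y^{a_i}(J\cap\mathfrak f_i).\]
Suppose that $y^{-b}J\subset J'\subset y^bJ$. Bases of $J$ and $J'$ adapted to $\mathfrak f$ differ by a triangular matrix with entries of degree at most $b$. Let $\delta_i\in[-b,b]$ be the degrees of its diagonal entries. Then
\[J'(\mathfrak f,a)=J(\mathfrak f,a+\delta)\quad\text{whenever }a_i-a_{i+1}\ge2b\text{ for all }i.\]
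Let $\nu(J,\mathfrak f)$ be the law of $J(\mathfrak f,a)$ for $a$ uniform in a large cube inside this region. This construction is equivariant, and
\[\|\nu(J,\mathfrak f)-\nu(J',\mathfrak f)\|_1\le\epsilon/2.\]
The measure $\nu(J,\mathfrak f)$ is carried by lattices between $y^{-R}J$ and $y^RJ$, where $R$ \emph{does not depend on $\mathbb F$}.

\medskip
\emph{Finite fields.} Let $\mathbb F=\mathcal A/\mathfrak q$ for a maximal ideal $\mathfrak q$. This field is finite. Let $p^m_\omega$ be the law, given $\omega$, of $\gamma_m$ modulo $\mathfrak q$. Since $\E\deg\gamma_m=o(m)$, its mean entropy $H_m$ is $o(m)$.

We now use the entropy argument of Kaimanovich--Vershik \cite{KV}. Given $\omega$, the mutual information between the first step and $\gamma_{m+1}$ modulo $\mathfrak q$ has mean $H_{m+1}-H_m$. So by Pinsker's inequality there is $m$ such that, for all $\sigma$,
\[\E\,\|p^{m+1}_\omega-\alpha(\omega,\sigma)p^m_{\omega\sigma}\|_1\le\epsilon/2.\]
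Reversing the edge gives the same inequality with $m$ and $m+1$ exchanged. Put $p_\omega=(p^m_\omega+p^{m+1}_\omega)/2$, fix a flag $\mathfrak f$, and set
\[\xi^{\mathfrak q}_\omega=\sum_g p_\omega(g)\,\nu(O^D,g\mathfrak f).\]
This satisfies the required inequality, and it is carried by lattices between $y^{-R}O^D$ and $y^RO^D$.

\medskip
\emph{Passage to the limit.} Choose a sequence of maximal ideals $\mathfrak q$ such that each non-zero element of $\mathcal A$ lies in only finitely many of them. Identify a lattice over $\mathcal A/\mathfrak q$ with the set of vectors of $\mathcal M$ that reduce into it. The maps $\xi^{\mathfrak q}$ then define probability measures on the compact space $\Omega\times2^{\mathcal M}$. Take a weak limit. Its second coordinate lies in $\mathcal X$ almost surely, since $R$ is fixed.

The maps $(\omega,I)\mapsto(\omega\sigma,\alpha(\omega,\sigma)^{-1}I)$ are continuous, and total variation is lower semicontinuous. So the conditional law of $I$ given $\omega$ has the required property.
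\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:reduce} it suffices to show that no model is non-amenable. Suppose that one is, with expansion constant $c$, and choose it so that $t$ is minimal. We may assume that its graphs are connected.

\medskip
\emph{The case $t=0$.} Here the labels are constant. After a translation, each $f_n$ takes values in a fixed finitely generated linear group. By \cite{GHW} this group has an $(\epsilon,R)$-witness $(\xi_g)$ for every $\epsilon$. Consider the functions $x\mapsto\xi_{f_n(x)}(g)$ on $V_n$, one for each $g$. Their supports have images of bounded size. Their total mass is $|V_n|$, and their total variation along edges is at most $\ep\Delta|V_n|$. Applying the expansion to their level sets gives $c\le\epsilon\Delta$, which is absurd. So $t\ge1$.

\medskip
\emph{Passing to a stabilizer.} Apply Proposition~\ref{prop:reiter} with $\epsilon<c/(8\Delta)$. After doubling $\epsilon$, we may assume that $\xi$ is locally constant, and that its values are finitely supported with a common denominator $q$. It can then be evaluated at the points of $V_n$.

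Consider the cover $V_n\times\mathcal X\times\mathbb N$, with
\[(x,I,i)\sigma=(x\sigma,\alpha(x,\sigma)^{-1}I,i).\]
Its subset $\{1\le i\le q\,\xi_x(I)\}$ has $q|V_n|$ elements. For most $n$, at most $cq|V_n|/4$ edges leave it. By Lemma~\ref{lem:persist} it contains a connected subgraph $V_n'$ that is $(c/4)$-expanding up to $N_n$.

Only finitely many modules $I$ occur. For most $n$, those occurring in $V_n'$ lie in a single orbit $\Gamma I_0$. Write $I=g_II_0$, and put
\[f_n'(x,I,i)=f_n(x)\,g_I(z_n).\]
This changes the sizes of images by a bounded factor. So $(V_n',f_n')$ is a non-amenable model whose labels lie in the stabilizer $\Gamma'$ of $I_0$.

The elements of $\Gamma'$ have bounded degree in $y$. Hence their eigenvalues, which are integral over $\C[y]$, have no poles at infinity and are constant. So their traces in $\GL_d(K)$ lie in the subfield $K_0\subset K$ of functions that are constant on $\mathcal C$. The coordinates are not all constant on $\mathcal C$, so $K_0$ has transcendence degree less than $t$.

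\medskip
\emph{Removing the unipotent part.} Over the algebraically closed field $\Qb^\U$, conjugate $\Gamma'$ into block upper triangular form with irreducible diagonal blocks. The traces of these blocks are sums of eigenvalues, so they are algebraic over $K_0$. After a further conjugation, the diagonal blocks therefore have entries in $\overline{K_0}$.

Translating and conjugating $f_n'$, we may assume that it takes block triangular values. Let $\pi$ be the projection to the diagonal blocks. Then $(V_n',\pi f_n')$ is a model with smaller $t$. By minimality, no sequence of its subgraphs is non-amenable.

Consequently, for each $\epsilon>0$ there is $N$ with the following property for most $n$. Every non-empty subgraph of $V_n'$ contains a set $A$ with $|\pi f_n'(A)|\le N$ and with fewer than $\epsilon|A|$ edges of the subgraph leaving it. Remove such sets successively, delete the edges between them, and apply Lemma~\ref{lem:persist}(2) with $\epsilon$ small. We obtain a connected non-amenable model $(V_n'',f_n')$ with $|\pi f_n'(V_n'')|\le N$.

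Choose a representative in $f_n'(V_n'')$ for each value of $\pi$. Every vertex of the image graph $f_n'(V_n'')$ is a unipotent matrix times one of these representatives. Along an edge, the unipotent factor is multiplied by one of a bounded number of elements of a nilpotent group of class less than $d$. So the balls of radius $r$ in the image graph have at most $C(r+1)^C$ vertices, uniformly in $n$.

Centre the balls at a vertex with the largest fibre, and let $B_r\subset V_n''$ be their preimages. Then $|B_r|\le C(r+1)^C|B_0|$. On the other hand, for each fixed $r$ and most $n$, expansion gives $|B_r|\ge(1+c')^r|B_0|$, with $c'>0$ independent of $r$. This contradiction completes the proof.\qed

\subsection{Proof of Corollary~\ref{cor:radius}}
Suppose that (1) fails for $X$ and $\epsilon$. Enumerate the words that are non-trivial in $\Gamma_X$. We can choose $z_n\in X$ with $|\rho(z_n)-\rho(\Gamma_X)|\ge\epsilon$ at which the first $n$ of these words are non-trivial. Then the marked groups generated by $z_n$ converge to $\Gamma_X$, which contradicts Corollary~\ref{cor:strong}.

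For (2) we argue by Noetherianity, as Fujiwara--Sela do for growth rates \cite{FS}. Given a sequence $(z_n)$, let $X$ be a minimal closed subvariety that contains infinitely many of its terms. Then $X$ is irreducible, and by (1) we have $\rho(z_n)\to\rho(\Gamma_X)$ along these terms. Each of the corresponding groups is a quotient of $\Gamma_X$, so $\rho(z_n)\ge\rho(\Gamma_X)$. Hence the sequence $\rho(z_n)$ is not strictly increasing.\qed

\end{document}
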